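\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ind}{\mathbf 1}
\newcommand{\br}{\beta_{\mathrm R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
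\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Harmonic pinnacles up to the roughening transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The 2D Discrete Gaussian model weights $\eta:\Z^2\to\Z$ by $\exp[-\beta\sum_{x\sim y}(\eta_x-\eta_y)^2]$. It is localized exactly when $\beta$ exceeds a roughening point $\br$. For large $\beta$, Lubetzky, Martinelli and Sly showed that its maximum in an $L\times L$ box takes one of two values $M,M+1$, where $M\sim\sqrt{(1/2\pi\beta)\log L\log\log L}$, and that a floor lifts the surface to one of two levels $H,H+1$, where $H\sim M/\sqrt2$.

We prove both statements for every $\beta>\br$, and identify the asymptotic law of the maximum. The range is optimal: for every $\beta\le\br$ we show that the maximum has order $\log L$. Contour expansions are replaced by an exponential moment bound for block averages, which is derived from Lammers's sharpness theorem and a discrete Pr\'ekopa--Leindler inequality.
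\end{abstract}
\maketitle

\section{Introduction}

For a finite $V\subset\Z^2$ and $\beta>0$, the \emph{Discrete Gaussian} (DG) model on $V$ is the following measure on functions $\eta:\Z^2\to\Z$ that vanish off $V$:
\[
\pi_V(\eta)\propto e^{-\beta\cH(\eta)}\,,\qquad \cH(\eta)=\sum_{x\sim y}(\eta_x-\eta_y)^2\,.
\]
The sum is over nearest-neighbor edges. We write $\Lambda=\{1,\dots,L\}^2$, and ``w.h.p.'' means with probability tending to $1$ as $L\to\infty$.

As $V\uparrow\Z^2$, the variance of $\eta_0$ stays bounded when $\beta$ is large~\cite{BW} and diverges when $\beta$ is small~\cite{FS}. It is monotone in $\beta$~\cite{AHPS}, so a single \emph{roughening point} $\br\in(0,\infty)$ separates the localized phase from the rough one. Lammers~\cite{Lam} proved that the surface is rough at $\br$, and that for $\beta>\br$ the measures $\pi_V$ converge to a measure $\pi$ with exponentially decaying covariances.

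The extremes of the localized surface have been studied at large $\beta$, where Peierls estimates and cluster expansions apply. Bricmont, El-Mellouki and Fr\"ohlich~\cite{BEF} showed that conditioning on $\eta\ge0$ (a \emph{floor}) drives the surface to a diverging height. Lubetzky, Martinelli and Sly~\cite{LMS} discovered that high points are the tips of \emph{harmonic pinnacles}, which are rounded multiples of a Green's function. From this they obtained the asymptotics and the two-point concentration of both the maximum and the height above a floor. Chen and Lubetzky~\cite{CL1,CL2} then determined the fluctuations, the limit shape and the emergence of the top level lines, again for large $\beta$. The constants found in~\cite{LMS} carry no low temperature correction, which suggests the following.

\begin{question}
Do the asymptotics and the two-point concentration of~\cite{LMS} hold for all $\beta>\br$?
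\end{question}

We show that they do, with the same constants.

\subsection{The maximum and large deviations in the localized phase}
For $\beta>\br$ and large $L$, set
\begin{equation}\label{eq:MH}
p_h=\pi(\eta_0\ge h)\,,\qquad M=\max\Big\{h:p_h\ge\frac{\log^5L}{L^2}\Big\}\,,\qquad H=\max\Big\{h:p_h\ge\frac{\log^{10}L}{L}\Big\}\,.
\end{equation}

\begin{maintheorem}\label{thm:max}
Fix any $\beta>\br$, and let $X_L=\max_{x\in\Lambda}\eta_x$ for $\eta\sim\pi_\Lambda$. Then $X_L\in\{M,M+1\}$ w.h.p., and
\begin{equation}\label{eq:M}
M^2=\frac1{2\pi\beta}\log L\,\big(\log\log L-\log\log\log L+O(1)\big)\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:poisson}
\lim_{L\to\infty}\ \sup_{h\in\Z}\big|\pi_\Lambda(X_L<h)-\exp(-L^2p_h)\big|=0\,.
\end{equation}
\end{maintheorem}

Taking $L=\lceil p_h^{-1/2}\rceil$ in~\eqref{eq:poisson} shows that two values are needed along a subsequence. Theorem~\ref{thm:max} rests on the following estimates, valid for all $\beta>\br$ (Theorem~\ref{thm:ld}):
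\begin{equation}\label{eq:ldintro}
p_h=\exp\Big[-\frac{2\pi\beta h^2}{\log h-\log\log h+O(1)}\Big]\,,\qquad
\frac{p_{h+1}}{p_h}=\exp\Big[-(4\pi\beta+o(1))\frac h{\log h}\Big]\,.
\end{equation}
For large $\beta$, the first is in~\cite{LMS}, and the second is given there up to constant factors in the exponent.

\subsection{Entropic repulsion above a floor}
Let $\varpi_V=\pi_V(\cdot\mid\eta\ge0)$. The \emph{$h$-level lines} of $\eta$ are the dual loops between $\{\eta\ge h\}$ and $\{\eta<h\}$. Such a loop is \emph{negative} if its inner side is the lower one, and \emph{macroscopic} if its diameter is at least $\log^2L$. Let $\Lambda^\circ$ be the set of sites at distance more than $5\lceil L/\log L\rceil$ from $\Lambda^c$, so that $|\Lambda^\circ|=(1-o(1))L^2$.

When $\beta$ is not large, a flat surface need not have most of its sites at one height. We therefore describe the plateau by comparing it with vertical shifts of $\pi$.

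\begin{maintheorem}\label{thm:floor}
Fix any $\beta>\br$. Then
\begin{equation}\label{eq:H}
H^2=\frac1{4\pi\beta}\log L\,\big(\log\log L-\log\log\log L+O(1)\big)\,,
\end{equation}
and $\eta\sim\varpi_\Lambda$ can be coupled with $\zeta\sim\pi$ and $\zeta'\sim\pi$ so that w.h.p.
\begin{equation}\label{eq:sandwich}
H+\zeta_x\le\eta_x\le H+1+\zeta'_x\qquad\text{for all but $o(L^2)$ sites $x\in\Lambda$.}
\end{equation}
In addition, the following hold w.h.p.
\begin{enumerate}[(i)]
\item For each $1\le h\le H$, exactly one $h$-level line surrounds $\Lambda^\circ$, and no macroscopic $h$-level line is adjacent to a site of $\Lambda^\circ$.
\item No $h$-level line with $h\ge H+2$ is macroscopic.
\item No negative level line surrounds a square of side $\log^2L$.
\end{enumerate}
\end{maintheorem}

In particular, the expected fraction of sites with height outside $\{H,H+1\}$ is at most $2p_1+o(1)$, and $p_1\to0$ as $\beta\to\infty$. The maximum above the floor is obtained by adding the two heights.

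\begin{maintheorem}\label{thm:floormax}
Fix any $\beta>\br$, and let $X_L^*=\max_{x\in\Lambda}\eta_x$ for $\eta\sim\varpi_\Lambda$. Then w.h.p.\ $X_L^*-(H+M)\in\{0,1,2\}$, where $H+M\sim\frac{1+\sqrt2}{2\sqrt{\pi\beta}}\sqrt{\log L\log\log L}$.
\end{maintheorem}

\begin{remark}\label{rem:one}
Outside a set of $L$ of logarithmic density zero, all three theorems give a single value (see \S\ref{sec:one}). For such $L$, w.h.p.\ $X_L=M$ and $X_L^*=H+M$; above the floor, no $(H+1)$-level line is macroscopic, and $\eta_x=H+\zeta_x$ at all but $o(L^2)$ sites.
\end{remark}

\subsection{The rough phase}
The hypothesis $\beta>\br$ in Theorem~\ref{thm:max} cannot be relaxed.

\begin{maintheorem}\label{thm:rough}
For every $0<\beta\le\br$ there are $c,C>0$ such that $c\log L\le X_L\le C\log L$ w.h.p.
\end{maintheorem}

For small $\beta$, the order $\log L$ is due to Wirth~\cite{Wirth}.

\subsection{Ideas of the proofs}
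The central estimate (Proposition~\ref{prop:block}) is that a field of strength $\kappa/r$ cannot lift a box $Q$ of radius $r$:
\begin{equation}\label{eq:blockintro}
\E\exp\Big[\frac\kappa r\sum_{x\in Q}\eta_x\Big]\le2\qquad\text{for all $r\ge1$, where $\kappa=\kappa(\beta)>0$.}
\end{equation}
Decay of covariances shows that the sign clusters of $\eta$ have small diameter. This alone does not make the cost of a large cluster proportional to its height. A discrete Pr\'ekopa--Leindler inequality supplies the proportionality, and an induction on $r$ then gives~\eqref{eq:blockintro}. A related property of the localized phase, the corner of the surface tension at zero slope, was studied by Durand and Lammers~\cite{DL} for the dual of the XY model.

To prove~\eqref{eq:ldintro} we subtract from $\eta$ the harmonic pinnacle of~\cite{LMS}, whose radius is of order $R=h/\log h$. This turns a field at the origin into a field spread over the base of the pinnacle, to which~\eqref{eq:blockintro} applies. Rounding the pinnacle to integers costs $e^{O(R^2)}$ at any temperature. The main term is $e^{-2\pi\beta R^2\log R(1+o(1))}$, so the leading constant is unaffected.

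Above a floor, we use the fact that $\eta\ge0$ has probability at least $e^{-O(L\log^2L)}$. If long paths of sites below $H$ were not very rare, the FKG inequality would glue them into many disjoint circuits. Each circuit would very likely enclose a downward pinnacle that crosses the floor, and avoiding all of these is too costly. The bound from above comes from~\eqref{eq:blockintro} and a descent through dyadic scales.

\subsection{Open problems}
Theorem~\ref{thm:floor} does not exclude further macroscopic level lines of height at most $H$ inside the strip $\Lambda\setminus\Lambda^\circ$. Nor does it exclude all long, thin negative level lines. In these respects it is weaker than the large $\beta$ statement of~\cite{LMS}, where loops are moreover measured by length. It would be interesting to close this gap, and to extend the limit laws of~\cite{CL1,CL2} to all $\beta>\br$. We also do not know whether the $O(1)$ term in~\eqref{eq:ldintro} converges.

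\subsection{Organization}
Section~\ref{sec:tools} collects correlation inequalities and proves~\eqref{eq:blockintro}. Theorem~\ref{thm:max} is proved in \S\ref{sec:ld}, Theorems~\ref{thm:floor} and~\ref{thm:floormax} in \S\ref{sec:floor}, and Theorem~\ref{thm:rough} in \S\ref{sec:rough}.

\section{Sign clusters and block averages}\label{sec:tools}

Distances and diameters are in the sup norm, $Q_r(x)$ is the set of sites within distance $r$ of $x$, and $Q_r=Q_r(0)$. We write $\partial V$ for the set of sites outside $V$ with a nearest neighbor in $V$. The measure with boundary condition $\xi$ is $\pi_V^\xi$. For $k\in\Z$, the measures $\pi_V^k$ and $\pi^k$ are the shifts of $\pi_V$ and $\pi$ by $k$. Expectation under $\pi_V$ is $\E_V$. Constants $c,C>0$ depend only on $\beta$ and may change from line to line. We put $(\Delta f)_x=\sum_{y\sim x}(f_x-f_y)$, so that $\cH(f)=\ip{\Delta f}f$.

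\subsection{Inequalities valid at all temperatures}
We use freely the standard FKG properties: for $F\subset V$, the measure $\pi_V^\xi(\cdot\mid\eta\ge0\text{ on }F)$ is positively associated, and is stochastically increasing in $\xi$ and in $F$.

If $g$ is integer-valued and supported in $V$, the substitution $\eta\mapsto\eta+g$ gives
\begin{equation}\label{eq:shift}
\E_Vf(\eta)=e^{-\beta\cH(g)}\,\E_V\big[f(\eta+g)\,e^{-2\beta\ip{\Delta g}\eta}\big]\qquad(f\ge0)\,.
\end{equation}
If $u$ is real-valued and supported in $V$, then $\sum_\eta e^{-\beta\cH(\eta-u)}\le\sum_\eta e^{-\beta\cH(\eta)}$ by Poisson summation. This is the classical Gaussian domination bound (cf.~\cite{FP}):
\begin{equation}\label{eq:gauss}
\E_V\,e^{2\beta\ip{\Delta u}\eta}\le e^{\beta\cH(u)}\,.
\end{equation}

The discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec~\cite{KL}, in the form~\cite[Theorem~1.2]{HKS}, reads as follows. If $f_1,\dots,f_4:\Z^n\to[0,\infty)$ satisfy
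\[
f_1(x)f_2(y)\le f_3\big(\lfloor\tfrac{x+y}2\rfloor\big)\,f_4\big(\lceil\tfrac{x+y}2\rceil\big)\qquad\text{for all }x,y\in\Z^n\,,
\]
with coordinatewise rounding, then $(\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)$. Part~(a) of the next lemma is due to Sheffield~\cite[\S8.2]{She}.

\begin{lemma}\label{lem:mid}
Let $V$ be finite.
\begin{enumerate}[(a)]
\item The sequences $\pi_V(\eta_0=h)$ and $\pi_V(\eta_0\ge h)$ are log-concave in $h$.
\item If $X$ is the average of $\eta$ over a finite set and $a\in\R$, then $\pi_V(X\ge2a+1)\le2\pi_V(X\ge a)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta^-=\lfloor\frac{\eta+\eta'}2\rfloor$ and $\eta^+=\lceil\frac{\eta+\eta'}2\rceil$. On each edge, the gradients of $\eta^-,\eta^+$ have the same sum as those of $\eta,\eta'$, and they differ by at most $1$. They therefore minimize the sum of squares among integer pairs with that sum. Hence $\pi_V(\eta)\pi_V(\eta')\le\pi_V(\eta^-)\pi_V(\eta^+)$. By the inequality above, $\pi_V(A)\pi_V(A')\le\pi_V(B)^2$ whenever $\eta\in A$ and $\eta'\in A'$ imply $\eta^\pm\in B$. This gives (a). For (b), take $A=\{X\ge2a+1\}$, $A'=\{X\ge0\}$ and $B=\{X\ge a\}$, and note that $\pi_V(A')\ge\frac12$ by symmetry.
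\end{proof}

Given $\eta$, declare each edge $xy$ with $\eta_x\eta_y>0$ open, independently, with probability $1-e^{-4\beta\eta_x\eta_y}$. All other edges are closed. Let $\omega$ be the set of open edges. Its connected components, including singletons, are the \emph{clusters}, and $\cC_x$ denotes the cluster of $x$.

Let $\fM(V)$ be the family of measures $\nu(\eta)\propto\pi_W(\eta)\exp[-\sum_xb_x|\eta_x|]$ with $W\subset V$ and $b\ge0$. We extend each of them to $(\eta,\omega)$ by the rule above, and let $\fM$ be the union of $\fM(V)$ over finite $V$. The next lemma is a form of the absolute-value FKG property of Lammers and Ott~\cite{LO}; we include the short proof.

\begin{lemma}\label{lem:abs}
Let $V$ be finite and $\nu\in\fM(V)$.
\begin{enumerate}[(a)]
\item Given $(|\eta|,\omega)$, the clusters on which $\eta\ne0$ have independent uniform signs.
\item $\E_\nu f\le\E_Vf$ for every increasing function $f\ge0$ of $(|\eta|,\omega)$.
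\item Let $K$ be the union of the clusters that meet a fixed set. Given $K$ and the configuration on it, the configuration off $K$, extended by zero, has a law in $\fM(V\setminus K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $|\eta|=a$, the signs form an Ising model with couplings $2\beta a_xa_y$, and $\omega$ is its random-cluster representation (see~\cite{Gri}). This gives (a), and shows that the conditional expectation of $f$ is increasing in $a$.

Under $\pi_V$, the probability of $|\eta|=a$ is a product of single-site factors times
\[
Z(a)=\sum_{\sigma\in\{\pm1\}^V}\exp\Big[2\beta\sum_{x\sim y}a_xa_y\sigma_x\sigma_y\Big]\,.
\]
By Griffiths's inequalities, $\partial_{a_x}\partial_{a_y}\log Z\ge0$ on $[0,\infty)^V$. So $|\eta|$ satisfies the FKG lattice condition. As $\nu$ is $\pi_V$ reweighted by a decreasing function of $|\eta|$, (b) follows.

For (c), note that a closed edge $xy$ has weight $e^{-\beta(|\eta_x|+|\eta_y|)^2}$ in the joint law, whatever the signs are. If $x\in K$ and $y\notin K$, this is a constant times $e^{-\beta\eta_y^2}e^{-2\beta|\eta_x||\eta_y|}$. The first factor is the weight of a zero boundary condition, and the second increases $b_y$.
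\end{proof}

\subsection{Consequences of localization}
Our input on the phase transition is the following.

\begin{theorem}[Lammers~\cite{Lam}]\label{thm:lammers}
If $\beta>\br$, then $\pi_V$ converges locally to a measure $\pi$ as $V\uparrow\Z^2$, and
\[
\pi(|\eta_0|\ge h)\le Ce^{-ch}\,,\qquad\operatorname{Cov}_\pi(\eta_x,\eta_y)\le Ce^{-c\dist(x,y)}\,.
\]
If $\beta\le\br$, then $\E_{Q_n}\eta_0^2\ge c\log n$ for all large $n$.
\end{theorem}

\emph{From here to the end of \S\ref{sec:floor} we fix $\beta>\br$.} The limit $\pi$ is a positively associated Gibbs measure, invariant under the symmetries of $\Z^2$ and under $\eta\mapsto-\eta$. By Lemma~\ref{lem:abs}(b) and symmetry,
\begin{equation}\label{eq:onesite}
\nu(\eta_x\ge h)=\nu(\eta_x\le-h)\le p_h\qquad(\nu\in\fM,\ h\ge1)\,.
\end{equation}
Let $\nu\in\fM(V)$ and $x\neq y$. For every finite $U\supset V$, Lemma~\ref{lem:abs} gives
\[
\nu(y\in\cC_x)\le\E_U\big[|\eta_x\eta_y|\,;\,y\in\cC_x\big]=\E_U[\eta_x\eta_y]\,.
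\]
Let $U\uparrow\Z^2$, using~\eqref{eq:onesite} for uniform integrability, and sum over distant $y$. This yields
\begin{equation}\label{eq:cluster}
\nu(\diam\cC_x\ge r)\le Ce^{-cr}\qquad(\nu\in\fM)\,.
\end{equation}

\begin{lemma}\label{lem:mix}
If $A\subset V$ and $\dist(A,V^c)\ge r$, the marginals of $\pi_V$ and $\pi$ on $A$ are within total variation distance $C|A|e^{-cr}$.
\end{lemma}
\begin{proof}
It suffices to compare $\pi_V$ with $\pi_U$ for finite $U\supset V$. By Lemma~\ref{lem:abs}(b), we can couple the two copies of $(|\eta|,\omega)$ monotonically. Let $A'$ be the $(r/2)$-neighborhood of $A$ and let $x\in A'$. Let $f$ be $|\eta_x|$, or the indicator that a given edge at $x$ is open. Conditioning on the union $K$ of the clusters meeting $V^c$, we get from Lemma~\ref{lem:abs}(b,c) that
\[
0\le\E_Uf-\E_Vf\le\E_U[f\,;\,x\in K]\le Ce^{-cr}\,.
\]
The last step uses Cauchy--Schwarz, \eqref{eq:onesite} and~\eqref{eq:cluster}. Thus, except with probability $C|A|e^{-cr}$, the two copies agree on $A'$ and its incident edges, and all clusters meeting $A$ lie in $A'$. In that case we give these clusters the same signs in both copies.
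\end{proof}

\begin{lemma}\label{lem:lowtail}
If $W\supset Q_s(x)$ is finite, $1\le d\le s$ and $h\ge1$, then
\[
\pi_W\big(\eta<h\text{ on }Q_s(x)\big)\le\exp\big[-c(s/d)^2p_h\big]+Cs^2e^{-cd}\,.
\]
\end{lemma}
\begin{proof}
Choose $N\ge c(s/d)^2$ sites $x_i$ at mutual distance at least $4d$, with $Q_d(x_i)\subset Q_s(x)$. By~\eqref{eq:cluster}, they lie in distinct clusters except with probability $Cs^2e^{-cd}$. When they do, the probability given $(|\eta|,\omega)$ that all $\eta_{x_i}<h$ is $2^{-\#\{i:|\eta_{x_i}|\ge h\}}$. This is a decreasing function of $|\eta|$, so its mean can only increase if we replace $W$ by $\bigcup_iQ_d(x_i)$. The mean then equals $(1-q)^N$, where $q=\pi_{Q_d}(\eta_0\ge h)$. Finally $(1-q)^N\le(1-p_h)^N+CNe^{-cd}$ by Lemma~\ref{lem:mix}.
\end{proof}

\subsection{An exponential moment for block averages}

\begin{proposition}\label{prop:block}
There is $\kappa=\kappa(\beta)>0$ such that, for every integer $r\ge1$, every $x$ and every $f$ with $|f|\le\frac\kappa r\ind_{Q_r(x)}$, we have $\E_Ve^{\ip f\eta}\le2$ for all finite $V$. The same bound holds under $\pi$.
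\end{proposition}
\begin{proof}
Let $S_r=\sum_{y\in Q_r}\eta_y$ and $\Psi(r,\lambda)=\sup_V\E_Ve^{\lambda S_r}$. For $\nu\in\fM$ and $|f|\le\lambda\ind_{Q_r(x)}$,
\begin{equation}\label{eq:cosh}
\E_\nu e^{\ip f\eta}=\E_\nu\prod_{\cC}\cosh\Big(\sum_{y\in\cC}f_y|\eta_y|\Big)\le\E_\nu\prod_{\cC}\cosh\Big(\lambda\!\!\sum_{y\in\cC\cap Q_r(x)}\!\!|\eta_y|\Big)\le\Psi(r,\lambda)\,,
\end{equation}
where the products are over clusters. The last step is Lemma~\ref{lem:abs}(b): the second product is increasing in $(|\eta|,\omega)$, since $\cosh(a+b)\ge\cosh a\cosh b$ for $a,b\ge0$. It thus suffices to prove that
\begin{equation}\label{eq:induct}
\Psi(r,\kappa/r)\le2\qquad\text{for all }r\ge1\,;
\end{equation}
the bound under $\pi$ then follows from Fatou's lemma.

We first choose the constants. Let $T_x=\sum_{y\in\cC_x}|\eta_y|$. By~\eqref{eq:onesite} and~\eqref{eq:cluster}, there is $A=A(\beta)$ such that
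\[
\|T_x\|_{L^4(\nu)}\le\sum_y\|\eta_y\|_{L^8(\nu)}\,\nu(y\in\cC_x)^{1/8}\le\sqrt A\qquad(\nu\in\fM)\,.
\]
Put $\rho=\lfloor r/64\rfloor$, and let $\cG$ be the event that every cluster meeting $Q_r$ has diameter at most $\rho$. By~\eqref{eq:cluster}, there are $c_0>0$ and $r_0\ge64$ such that $\pi_V(\cG^c)\le e^{-32-c_0r}$ for all $V$ and all $r\ge r_0$. For fixed $r$, \eqref{eq:onesite} and H\"older's inequality show that $\Psi(r,\lambda)\to1$ as $\lambda\to0$. We may therefore fix $\kappa>0$ so that~\eqref{eq:induct} holds for $r<r_0$, and
\[
288\kappa\le c_0\,,\qquad9A(32\kappa)^2\le\log2\,.
\]

Now let $r\ge r_0$, and assume~\eqref{eq:induct} for $\rho$. Put $\lambda=32\kappa/r$, so that $2\lambda\le\kappa/\rho$. If $\diam\cC_x\le\rho$ then $\cC_x\subset Q_\rho(x)$. So~\eqref{eq:cosh} and $e^u\le2\cosh u$ give $\E_\nu[e^{2\lambda T_x};\diam\cC_x\le\rho]\le4$. Since $\cosh u-1\le\frac12u^2e^u$ for $u\ge0$, Cauchy--Schwarz yields
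\[
\E_\nu\big[\cosh(\lambda T_x)\,;\,\diam\cC_x\le\rho\big]\le1+A\lambda^2\qquad(\nu\in\fM)\,.
\]
Reveal the clusters meeting $Q_r$ one at a time. There are at most $|Q_r|\le9r^2$ steps, and by Lemma~\ref{lem:abs}(c) the last bound applies at each of them. Writing $Y=\frac\kappa rS_r$, we obtain
\[
\E_V\big[e^{32Y};\cG\big]\le\E_V\Big[\prod_{\cC\cap Q_r\ne\emptyset}\cosh\Big(\lambda\sum_{y\in\cC}|\eta_y|\Big)\,;\,\cG\Big]\le(1+A\lambda^2)^{9r^2}\le2\,.
\]
Let $\theta=\kappa|Q_r|/r\le9\kappa r$ and $y_0=1+\theta$. Then $\pi_V(\cG^c)\le e^{-32y_0}$, and hence
\begin{equation}\label{eq:seed}
\pi_V(Y\ge y)\le3e^{-32y}\qquad(0\le y\le y_0)\,.
\end{equation}

It remains to treat $y>y_0$. As $Y/\theta$ is an average of $\eta$, Lemma~\ref{lem:mid}(b) says that $\pi_V(Y\ge2y+\theta)\le2\pi_V(Y\ge y)^2$. Define $y_{j+1}=2y_j+\theta$, so that $y_j\le2^{j+1}y_0$. Iterating from~\eqref{eq:seed},
\[
2\pi_V(Y\ge y_j)\le\big(6e^{-32y_0}\big)^{2^j}\le e^{-16\cdot2^jy_0}\le e^{-4y_{j+1}}\,.
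\]
Together with~\eqref{eq:seed}, this gives $\pi_V(Y\ge y)\le3e^{-4y}$ for all $y\ge0$. Therefore $\E_Ve^Y\le1+\int_0^\infty3e^{-3y}\,dy=2$, which completes the induction.
\end{proof}

\section{Large deviations and proof of Theorem~\ref{thm:max}}\label{sec:ld}

\begin{theorem}\label{thm:ld}
Fix $\beta>\br$ and write $R=h/\log h$. As $h\to\infty$,
\begin{align}
p_h&=\exp\big[-2\pi\beta h^2/\log R+O(R^2)\big]\,,\label{eq:ph}\\
p_{h+1}/p_h&=\exp\big[-(4\pi\beta+o(1))R\big]\,,\label{eq:ratio}\\
\sup_{z\ne0}\pi(\eta_z\ge h\mid\eta_0\ge h)&\le e^{-cR^2}\,.\label{eq:twopoint}
\end{align}
\end{theorem}

The profile of the pinnacle is the following smoothed Green's function.

\begin{lemma}\label{lem:green}
For every integer $r\ge30$ there are $G,w:\Z^2\to\R$, supported in $Q_r$, such that $\Delta G=\delta_0-w$, $|w|\le Cr^{-2}$, and $|G|\le C$ on the support of $w$. Both $G_0$ and $\cH(G)$ equal $\frac1{2\pi}\log r+O(1)$.
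\end{lemma}
\begin{proof}
Let $a$ be one quarter of the potential kernel of simple random walk. Then $a(0)=0$, $\Delta a=-\delta_0$, and $a(x)=\frac1{2\pi}\log|x|_2+a_*+O(|x|_2^{-2})$ for a constant $a_*$~\cite[Theorem~4.4.4]{LL}. Fix a smooth $\chi$ on $\R^2$ that equals $1$ on $\{|v|_2\le\frac14\}$ and $0$ on $\{|v|_2\ge\frac12\}$. Set
\[
G_x=\chi(x/r)\Big(\frac1{2\pi}\log r+a_*-a(x)\Big)\,,\qquad w=\delta_0-\Delta G\,.
\]
Then $w_x=0$ for $|x|_2\le r/5$. For $|x|_2\ge r/6$ we have $G_x=\psi(x/r)+O(r^{-2})$, where $\psi(v)=-\frac1{2\pi}\chi(v)\log|v|_2$ is smooth away from $0$. This gives the bounds on $w$ and $G$. Finally, $\cH(G)=G_0-\ip wG=G_0+O(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ld}, Eq.~\eqref{eq:ph}}
We start with the lower bound. Take $r=\lceil R\rceil$, $\phi=hG/G_0$, $g=\lfloor\phi\rfloor$ and $u=\phi-g$. Then $g_0=h$, $u_0=0$ and $\cH(u)=O(R^2)$, so
\[
\cH(g)=\cH(\phi)+\frac{2h}{G_0}\ip wu+\cH(u)=\frac{2\pi h^2}{\log R}+O(R^2)\,.
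\]
For $V\supset Q_r$, \eqref{eq:shift}, Jensen's inequality and the symmetry $\eta\mapsto-\eta$ give
\[
\frac{\pi_V(\eta_0=h)}{\pi_V(\eta_0=0)}=e^{-\beta\cH(g)}\,\E_V\big[e^{-2\beta\ip{\Delta g}\eta}\mid\eta_0=0\big]\ge e^{-\beta\cH(g)}\,.
\]
Let $V\uparrow\Z^2$, and note that $\pi(\eta_0=0)>0$ by the Gibbs property.

For the upper bound, let $t\ge1$. Take $r=\lceil C_1t\rceil$, with $C_1\ge30$ a constant so large that $2t|w|\le\kappa/r$. Now put $\phi=tG/(2\beta)$, $g=\lfloor\phi\rfloor$ and $u=\phi-g$. Since $2\beta\Delta g=t\delta_0-tw-2\beta\Delta u$, \eqref{eq:shift} gives, for $V\supset Q_r$,
\[
\E_Ve^{t\eta_0}=e^{tg_0-\beta\cH(g)}\,\E_V\exp\big[t\ip w\eta+2\beta\ip{\Delta u}\eta\big]\,.
\]
By Cauchy--Schwarz, Proposition~\ref{prop:block} and~\eqref{eq:gauss}, the last expectation is at most $\sqrt2\,e^{2\beta\cH(u)}=e^{O(t^2)}$. Moreover, $tg_0=2\beta\ip{\Delta\phi}g+t\ip wg$, so
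\[
tg_0-\beta\cH(g)=\beta\cH(\phi)-\beta\cH(u)+t\ip wg\le\frac{t^2\log t}{8\pi\beta}+O(t^2)\,.
\]
Markov's inequality now yields $\log p_h\le-th+\frac{t^2\log t}{8\pi\beta}+O(t^2)$. Choose $t=4\pi\beta h/\log R$. Then $t\asymp R$ and $\log t=\log R+O(1)$, and the bound becomes $-2\pi\beta h^2/\log R+O(R^2)$.\qed

\subsection{Proof of Theorem~\ref{thm:ld}, Eq.~\eqref{eq:ratio}}
By Lemma~\ref{lem:mid}(a), $t_h:=\log(p_h/p_{h+1})$ is nondecreasing. Hence, for $k=\lfloor h/\sqrt{\log h}\rfloor$,
\[
\frac1k\log\frac{p_{h-k}}{p_h}\le t_h\le\frac1k\log\frac{p_h}{p_{h+k}}\,.
\]
On $[h-k,h+k]$, the derivative of $x\mapsto2\pi\beta x^2/\log(x/\log x)$ is $(4\pi\beta+o(1))R$. By~\eqref{eq:ph}, both bounds are $(4\pi\beta+o(1))R+O(R^2/k)$, and $R^2/k=o(R)$.\qed

\subsection{Proof of Theorem~\ref{thm:ld}, Eq.~\eqref{eq:twopoint}}
As in~\cite{LMS}, we distinguish cases according to the neighbors of $z$. Let $m$ be their average height, and put $s=\lfloor t_h/(20\beta)\rfloor\asymp R$. Given all other heights, $\eta_z=j$ has probability $e^{-4\beta(j-m)^2}$ divided by a number in $[c,C]$.

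If $m\le h-s$, the conditional probability of $\eta_z\ge h$ is at most $Ce^{-4\beta s^2}$. If $m>h-s$, the conditional probability of $\eta_z\ge h+s$ is at least $ce^{-16\beta s^2}$. Thus
\[
\pi(m>h-s)\le Ce^{16\beta s^2}p_{h+s}\le Ce^{16\beta s^2-st_h}p_h\le Ce^{-4\beta s^2}p_h\,.
\]
Adding the two cases gives $\pi(\eta_0\ge h,\,\eta_z\ge h)\le Ce^{-4\beta s^2}p_h$.\qed

\subsection{Proof of Theorem~\ref{thm:max}}
Let $(h,\alpha)$ be $(M,2)$ or $(H,1)$. By~\eqref{eq:MH} and~\eqref{eq:ph}, applied at $h$ and $h+1$,
\[
2\pi\beta h^2/\log R=\alpha\log L+O(R^2)\,.
\]
Hence $R^2\asymp\log L/\log\log L$ and $h^2=\frac\alpha{2\pi\beta}\log L\,(\log R+O(1))$. This proves~\eqref{eq:M} and~\eqref{eq:H}. By~\eqref{eq:ratio}, we also have, for large $L$,
\begin{equation}\label{eq:gap}
L^2p_{M+2}\le1/\log L\,,\qquad Lp_{H+2}\le1/\log L\,.
\end{equation}

By~\eqref{eq:onesite}, $\pi_\Lambda(X_L\ge M+2)\le L^2p_{M+2}=o(1)$. Lemma~\ref{lem:lowtail} with $s=\lfloor L/3\rfloor$ and $d=\lceil\log^2L\rceil$ gives $\pi_\Lambda(X_L<M)\le L^{-c}$. This proves the two-point concentration. It also proves~\eqref{eq:poisson} uniformly over $h\ne M+1$.

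Let $h=M+1$, so that $L^2p_h<\log^5L$. Let $A$ be the set of sites at distance more than $2d$ from $\Lambda^c$, and put $I_x=\ind\{\eta_x\ge h\}$. By~\eqref{eq:onesite}, w.h.p.\ $I_x=0$ on $\Lambda\setminus A$. By Lemma~\ref{lem:mix}, $\lambda:=\sum_{x\in A}\E_\Lambda I_x=L^2p_h+o(1)$. The Chen--Stein bound~\cite[Theorem~1]{AGG} states that $|\pi_\Lambda(\sum_{x\in A}I_x=0)-e^{-\lambda}|\le b_1+b_2+b_3$, where, with $x,y$ ranging over $A$,
\begin{gather*}
b_1=\sum_{\dist(x,y)\le d}\E_\Lambda I_x\,\E_\Lambda I_y\,,\qquad b_2=\sum_{0<\dist(x,y)\le d}\E_\Lambda[I_xI_y]\,,\\
b_3=\sum_x\E_\Lambda\big|\E_\Lambda[I_x\mid I_y:y\notin Q_d(x)]-\E_\Lambda I_x\big|\,.
\end{gather*}
We have $b_1\le CL^2d^2p_h^2=o(1)$. By Lemma~\ref{lem:mix} and~\eqref{eq:twopoint}, $b_2\le CL^2d^2(p_he^{-cR^2}+e^{-cd})=o(1)$.

For $b_3$, let $K$ be the union of the clusters meeting $Q_d(x)^c$. Let $Z$ be the conditional expectation of $I_x$ given $K$ and the configuration on it. By Lemma~\ref{lem:abs}(c) and~\eqref{eq:onesite}, $Z\le p_h+\ind\{x\in K\}$, while $\E_\Lambda Z\ge p_h-Ce^{-cd}$. So by~\eqref{eq:cluster},
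\[
\E_\Lambda|Z-\E_\Lambda Z|=2\,\E_\Lambda(Z-\E_\Lambda Z)^+\le Ce^{-cd}\,.
\]
This conditioning is finer than the one in $b_3$, whence $b_3\le CL^2e^{-cd}=o(1)$.\qed

\section{Entropic repulsion: proofs of Theorems~\ref{thm:floor} and~\ref{thm:floormax}}\label{sec:floor}

\subsection{Paths, screens and level lines}
A \emph{path} is a sequence of sites in which consecutive sites are within distance $1$; diagonal steps are allowed. Let $\cA^{\ge k}(x,s)$ be the event that a path in $\{\eta\ge k\}$ joins $x$ to a site at distance $s$ from $x$. It depends only on $\eta$ in $Q_s(x)$. Define $\cA^{\le k}(x,s)$ similarly.

\begin{definition}[Level lines]
Consider the edges dual to the pairs $x\sim y$ with $\eta_x<h\le\eta_y$. Wherever four of them meet, split them into two turns along a fixed diagonal. The resulting loops are the $h$-level lines.
\end{definition}

The sites along one side of an $h$-level line form a path in $\{\eta\ge h\}$, and those along the other side form a path in $\{\eta\le h-1\}$. The $h$-level lines around a given site are nested, and are alternately positive and negative.

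\begin{definition}[Screens]
For finite $A,B$, let $\cS^{\le k}(A,B)$ be the event that some set $W$ with $A\subset W\subset B$ has $\eta\le k$ on $\partial W$. Define $\cS^{\ge k}(A,B)$ similarly.
\end{definition}

A union of such sets $W$ is again one, so on this event there is a largest, which we call the \emph{screened domain}. Whether it equals a given $W$ is determined by $\eta$ on $(B\cup\partial B)\setminus W$. Thus, given the screened domain and the heights outside it, the heights inside have the Gibbs law with boundary values at most $k$. We will also use that
\begin{equation}\label{eq:screen}
\bigcap_{x\in\partial A}\cA^{\ge k+1}(x,s)^c\subset\cS^{\le k}(A,B)\qquad\text{if $B$ contains the $s$-neighborhood of $A$.}
\end{equation}
To see this, add to $A$ all sites joined to $\partial A$ by a path in $\{\eta\ge k+1\}$. These facts, and the next two lemmas, have mirror images under $\eta\mapsto-\eta$, which we use without comment.

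The following is a standard gluing argument from planar percolation. Let $\cJ(z,y)$ be the event that a path in $\{\eta\le k\}\cap Q_s(z)$ joins $z$ to $z+y$.

\begin{lemma}\label{lem:glue}
Let $\mu$ be a positively associated law on height functions, and let $\dist(0,y)=s\ge1$. Suppose that $\mu(\cJ(z,\sigma y))\ge\theta$ for all $z\in Q_{4s}(x)$ and all eight symmetries $\sigma$ of the square. Then $\mu\big(\cS^{\le k}(Q_s(x),Q_{5s}(x))\big)\ge\theta^{32}$.
\end{lemma}
\begin{proof}
List cyclically the $16$ points of $x+2s\Z^2$ at distance $4s$ from $x$. For consecutive points $z,z'$, choose $\sigma$ so that $z+\sigma y$ lies on the common side of $Q_s(z)$ and $Q_s(z')$. Reflecting in that side gives $\sigma'$ with $z'+\sigma'y=z+\sigma y$. With probability at least $\theta^{32}$, all $32$ corresponding events $\cJ$ occur. Then each $z$ is joined to $z'$ inside the rectangle $Q_s(z)\cup Q_s(z')$. We obtain a closed path in $\{\eta\le k\}\cap Q_{5s}(x)$ that avoids $Q_s(x)$ and winds once around it.

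Let $W$ consist of the sites off this path with nonzero winding number. Then $Q_s(x)\subset W\subset Q_{5s}(x)$. A nearest-neighbor edge with both ends off the path does not cross it, so $\partial W$ lies on the path.
\end{proof}

Together with Proposition~\ref{prop:block}, this gives a substitute for the Peierls bound.

\begin{lemma}\label{lem:peierls}
Let $s\ge1$.
\begin{enumerate}[(a)]
\item If $B\subset V$ are finite, then $\pi_V\big(\cS^{\ge1}(Q_s(x),B)\big)\le4e^{-4\kappa s}$. The same holds under $\pi$.
\item $\pi(\cA^{\ge1}(x,s))\le Ce^{-cs}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X$ be the average of $\eta$ over $Q_s(x)$. Given the screened domain $W$, the law inside it dominates $\pi_W^1$, under which $X\ge1$ with probability at least $\frac12$. On the other hand, by Proposition~\ref{prop:block}, the event $X\ge1$ has probability at most $2e^{-\kappa|Q_s|/s}\le2e^{-4\kappa s}$. This gives (a).

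Let $\theta$ be the probability in (b). There are $8s$ sites at distance $s$ from $x$. One of them is joined to $x$ in $\{\eta\ge1\}\cap Q_s(x)$ with probability at least $\theta/(8s)$. By the invariance of $\pi$, Lemma~\ref{lem:glue} and (a), we get $(\theta/8s)^{32}\le4e^{-4\kappa s}$.
\end{proof}

\subsection{A lower bound on the height of the surface}

\begin{proposition}\label{prop:rise}
Let $n$ be large and $s=\lfloor\sqrt n\rfloor$, and let $h\ge1$ satisfy $p_h\ge n^{-1}\log^9n$. For every finite $V\supset Q_{2n}(x)$,
\[
\varpi_V\big(\cA^{\le h-1}(x,s)\big)\le e^{-c\log^3n}\,.
\]
\end{proposition}
\begin{proof}
We first bound the cost of the floor. Let $k=\lceil\log n\rceil$ and $g=k\ind_{Q_n}$, so that $\cH(g)=4(2n+1)k^2$. By~\eqref{eq:onesite} and~\eqref{eq:ph}, the symmetric event $\{\max|\eta|\le k\}$ has $\pi_{Q_n}$-probability at least $\frac12$. Apply~\eqref{eq:shift}, restrict to this event and use Jensen's inequality to get
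\begin{equation}\label{eq:cost}
\pi_{Q_n}(\eta\ge0)\ge\tfrac12e^{-\beta\cH(g)}\ge e^{-Cn\log^2n}\,.
\end{equation}

The measure $\varpi_V$ is stochastically increasing in $V$. Indeed, for $V\subset V'$ it is $\varpi_{V'}$ conditioned on the decreasing event that $\eta\le0$ off $V$. So it suffices to bound $\theta=\varpi_{Q_{2n}}(\cA^{\le h-1}(0,s))$.

Define $\cJ$ using paths in $\{\eta\le h-1\}$. For some $y$ at distance $s$ from $0$, we have $\varpi_{Q_{2n}}(\cJ(0,\sigma y))\ge\theta/(8s)$ for all $\sigma$. If $z\in Q_n$ then $Q_n\subset Q_{2n}(z)$. As the events $\cJ$ are decreasing, it follows that
\[
\varpi_{Q_n}(\cJ(z,\sigma y))\ge\theta/(8s)\qquad(z\in Q_n)\,.
\]
Choose $N\ge cn$ disjoint boxes $Q_{5s+1}(x_i)\subset Q_n$, and let $\cS=\bigcap_i\cS^{\le h-1}(Q_s(x_i),Q_{5s}(x_i))$. By Lemma~\ref{lem:glue} and FKG,
\begin{equation}\label{eq:many}
\varpi_{Q_n}(\cS)\ge(\theta/8s)^{32N}\,.
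\end{equation}

Now work under $\pi_{Q_n}$. On $\cS$, condition on the $N$ screened domains $W_i$ and on the heights outside them. The configurations in the $W_i$ are then independent, and dominated by $\pi_{W_i}^{h-1}$. By symmetry and Lemma~\ref{lem:lowtail} with $d=\lceil\log^3n\rceil$,
\[
\pi_{W_i}^{h-1}\big(\eta\ge0\text{ on }Q_s(x_i)\big)=\pi_{W_i}\big(\eta<h\text{ on }Q_s(x_i)\big)\le e^{-c\log^3n}\,.
\]
Hence $\pi_{Q_n}(\cS,\,\eta\ge0)\le e^{-cN\log^3n}$. Dividing by~\eqref{eq:cost} and comparing with~\eqref{eq:many}, we find that $(\theta/8s)^{32}\le\exp[-c\log^3n+C\log^2n]$, as required.
\end{proof}

\subsection{An upper bound on the height of the surface}
For the rest of this section, $d=\lfloor\frac14\log^2L\rfloor$.

\begin{proposition}\label{prop:stay}
Let $k=k(L)\ge0$ satisfy $p_{k+1}\le1/(L\log L)$, and let $\eta\sim\varpi_\Lambda$.
\begin{enumerate}[(a)]
\item W.h.p., $\cA^{\ge k+1}(x,d)$ occurs for no $x\in\Lambda$.
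\item $\varpi_\Lambda(X_L^*\ge k+h)\le2L^2p_h+o(1)$, uniformly in $h\ge1$.
\item $\eta$ can be coupled with $\zeta'\sim\pi$ so that $\E\sum_{x\in\Lambda}(\eta_x-k-\zeta_x')^+=O(L^2/\log L)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $p=p_{k+1}$ and $F=\Lambda\cup\partial\Lambda$, and let $\mu=\pi^k(\cdot\mid\eta\ge0\text{ on }F)$. On $\Lambda$, the measure $\mu$ dominates $\pi^k$ by FKG. It also dominates $\varpi_\Lambda$, as one sees by conditioning on $\partial\Lambda$. It therefore suffices to prove (a) and (b) under $\mu$. By FKG and~\eqref{eq:onesite},
\begin{equation}\label{eq:cheap}
\pi^k(\eta\ge0\text{ on }F)\ge e^{-2p|F|}\ge e^{-CL/\log L}\,,\qquad\pi_W^k(\eta\ge0\text{ on }W)\ge e^{-2p|W|}\,.
\end{equation}
Suppose that, under $\mu$, we condition on a screened domain $W$ with boundary values at most $k$. The law in $W$ is then dominated by $\pi_W^k(\cdot\mid\eta\ge0\text{ on }W)$. So every increasing event $\cB$ in $W$ has conditional probability at most
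\begin{equation}\label{eq:inside}
e^{2p|W|}\,\pi_W^k(\cB)\,.
\end{equation}

(a) Let $D_j=2^jd$, and let $J$ be minimal with $D_J\ge L$. Let $\cB_j$ be the event that $\cA^{\ge k+1}(x,D_j)$ occurs for some $x$ within distance $4D_j$ of $\Lambda$. By Lemma~\ref{lem:peierls}(b) and~\eqref{eq:cheap}, $\mu(\cB_J)\le e^{-cL}$.

Let $j<J$ and $\dist(x,\Lambda)\le4D_j$. Every site of $\partial Q_{2D_j}(x)$ is within distance $4D_{j+1}$ of $\Lambda$. By~\eqref{eq:screen}, the event $\cB_{j+1}^c$ thus implies $\cS^{\le k}(Q_{2D_j}(x),Q_{4D_j}(x))$. For any possible screened domain $W$, Lemmas~\ref{lem:mix} and~\ref{lem:peierls}(b) give $\pi_W^k(\cA^{\ge k+1}(x,D_j))\le Ce^{-cD_j}$. Also $p|W|\le81pD_j^2=o(D_j)$, since $D_j<L$. Now~\eqref{eq:inside} and a union bound over $x$ give $\mu(\cB_j\setminus\cB_{j+1})\le CL^2e^{-cD_j}$. Summing over $j$ shows that $\mu(\cB_0)=o(1)$.

(b) By~\eqref{eq:screen}, $\cB_0^c$ implies $\cS^{\le k}(\{x\},Q_d(x))$ for each $x\in\Lambda$. So~\eqref{eq:inside} and~\eqref{eq:onesite} give $\mu(\eta_x\ge k+h,\,\cB_0^c)\le e^{2p|Q_d|}p_h\le2p_h$. Now sum over $x$.

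(c) By Jensen's inequality, Proposition~\ref{prop:block} and~\eqref{eq:cheap},
\[
\frac\kappa L\,\E_\mu\sum_{x\in\Lambda}(\eta_x-k)\le\log\E_\mu\exp\Big[\frac\kappa L\sum_{x\in\Lambda}(\eta_x-k)\Big]\le\log2+\frac{CL}{\log L}\,.
\]
Couple $\eta\sim\varpi_\Lambda$, $\tilde\eta\sim\mu$ and $\zeta'\sim\pi$ so that $\tilde\eta\ge\eta$ and $\tilde\eta\ge k+\zeta'$ on $\Lambda$. Then $(\eta_x-k-\zeta'_x)^+\le\tilde\eta_x-k-\zeta'_x$. Since $\E\zeta'_x=0$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:floor}}
Eq.~\eqref{eq:H} was proved together with~\eqref{eq:M}. Let $n=\lceil L/\log L\rceil$, $s=\lfloor\sqrt n\rfloor$ and $\Lambda^{(j)}=\{x:\dist(x,\Lambda^c)>jn\}$, so that $\Lambda^\circ=\Lambda^{(5)}$. By~\eqref{eq:MH}, $np_H\ge\log^9n$. Proposition~\ref{prop:rise} shows that, with probability $1-e^{-c\log^3L}$,
\begin{equation}\label{eq:nolow}
\cA^{\le H-1}(x,s)\text{ occurs for no }x\in\Lambda^{(2)}\,.
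\end{equation}
This implies $\cS^{\ge H}(\Lambda^{(3)},\Lambda)$. Given the corresponding screened domain $W$, the law in $W$ dominates $\pi_W^H$. By Lemma~\ref{lem:mix}, we can therefore couple $\eta$ with $\zeta\sim\pi$ so that
\begin{equation}\label{eq:below}
\eta\ge H+\zeta\text{ on }\Lambda^{(4)}\qquad\text{with probability }1-e^{-c\log^3L}\,.
\end{equation}
By~\eqref{eq:gap}, Proposition~\ref{prop:stay} applies with $k=H+1$. Its part (c), Markov's inequality and~\eqref{eq:below} give~\eqref{eq:sandwich}.

If an $h$-level line is macroscopic, then $\cA^{\ge h}(x,d)$ holds at every site $x$ along its upper side, and $\cA^{\le h-1}(x,d)$ holds at every site along its lower side. So item (ii) follows from Proposition~\ref{prop:stay}(a).

We turn to (iii). By (ii), it suffices to consider $1\le h\le H+1$. Suppose that a negative $h$-level line surrounds $Q_{d+1}(x)$, and let $U$ be the set of sites it surrounds. Then $\eta\ge h$ on $\partial U$, so $\partial U\subset\Lambda$ and hence $U\subset\Lambda$. Thus $\cS^{\ge h}(Q_d(x),\Lambda)$ holds, with a screened domain $W\supset U$.

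For a set $B$, let $B^-$ consist of the sites of $B$ all of whose nearest neighbors are in $B$. Then $Q_d(x)\subset U^-\subset W^-$, and $\eta\le h-1$ on $\partial(U^-)$. So $\cS^{\le h-1}(Q_d(x),W^-)$ holds as well. This is a decreasing event in $W$, and given $W$ the law there dominates $\pi_W^h$. By Lemma~\ref{lem:peierls}(a), its conditional probability is at most $4e^{-4\kappa d}$. A union bound over $x$ and $h$ proves (iii).

Finally, let $1\le h\le H$. On the event~\eqref{eq:nolow}, planar duality provides a nearest-neighbor circuit in $\{\eta\ge H\}$ around $\Lambda^{(3)}$. This circuit crosses no $h$-level line, and $\eta=0$ off $\Lambda$. Hence some $h$-level line surrounds the circuit, and with it $\Lambda^\circ$. If two $h$-level lines surrounded $\Lambda^\circ$, the second outermost would be negative, contrary to (iii). Moreover, by~\eqref{eq:below} and Lemma~\ref{lem:peierls}(b), w.h.p.\ $\cA^{\le H-1}(x,d)$ fails for all $x\in\Lambda^\circ\cup\partial\Lambda^\circ$. So no macroscopic $h$-level line is adjacent to a site of $\Lambda^\circ$, and (i) is proved.\qed

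\subsection{Proof of Theorem~\ref{thm:floormax}}
Proposition~\ref{prop:stay}(b) with $k=H+1$ and $h=M+2$, combined with~\eqref{eq:gap}, gives $X_L^*\le H+M+2$ w.h.p. For the lower bound, recall that w.h.p.\ there is a screened domain $W\supset\Lambda^{(3)}$ in which the law dominates $\pi_W^H$. Apply Lemma~\ref{lem:lowtail} to a box of radius $\lfloor L/3\rfloor$ in $W$, with $h=M$. This shows that $X_L^*\ge H+M$ w.h.p.\qed

\subsection{Proof of Remark~\ref{rem:one}}\label{sec:one}
Call $L$ \emph{regular} if $L^2p_{M+1}\le1/\log L$ and $Lp_{H+1}\le1/\log L$. Let $N$ be large. If a large $L\le N$ is not regular, then for some $h\le(\log N)^{2/3}$, one of $L^2p_h$ and $Lp_h$ lies in $[1/\log N,\log^{10}N]$. For each $h$, these $L$ contribute $O(\log\log N)$ to $\sum1/L$. So the irregular $L$ have logarithmic density zero.

For regular $L$, \eqref{eq:poisson} gives $X_L=M$ w.h.p., and Proposition~\ref{prop:stay} applies with $k=H$. Its parts (a) and (b) exclude macroscopic $(H+1)$-level lines and give $X_L^*=H+M$. Since $\zeta$ and $\zeta'$ are centered, part (c) gives $\E\sum_{x\in\Lambda^\circ}(\eta_x-H-\zeta_x)\le CL^2/\log L$. The negative parts of these summands vanish on the event in~\eqref{eq:below}, and are always at most $H+|\zeta_x|$. Their expected sum is therefore $o(1)$, and $\E\sum_{x\in\Lambda^\circ}|\eta_x-H-\zeta_x|=o(L^2)$.\qed

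\section{The rough phase: proof of Theorem~\ref{thm:rough}}\label{sec:rough}

Fix $\beta\le\br$. Let $G_\Lambda$ be the inverse of $\Delta$ on $\Lambda$ with zero boundary conditions, so that $G_\Lambda(x,x)\le C\log L$. Applying~\eqref{eq:gauss} to multiples of $G_\Lambda(x,\cdot)$ gives
\begin{equation}\label{eq:roughtail}
\pi_\Lambda(|\eta_x|\ge a)\le2e^{-ca^2/\log L}\qquad(a\ge0)\,.
\end{equation}
The upper bound on $X_L$ follows by a union bound.

For the lower bound we use an inequality of Regev and Stephens-Davidowitz~\cite[Theorem~2.1]{RS}, whose work was previously applied to the DG model in~\cite{AHPS}. If $\Gamma$ is a lattice in Euclidean space and $\Theta(v)=\sum_{\gamma\in\Gamma}e^{-\beta|\gamma+v|_2^2}$, then
\[
\Theta(u)^2\,\Theta(v)^2\le\Theta(0)^2\,\Theta(u+v)\,\Theta(u-v)\,.
\]
The lattice need not have full rank, since components orthogonal to it contribute equally to both sides.

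Let $n=\lfloor\sqrt L\rfloor$. Let $\Gamma$ consist of the gradients, on the edges meeting $Q_n$, of integer-valued functions supported in $Q_n\setminus\{0\}$. Take $v$ to be the gradient of $j\delta_0$. Take $u$ to be the gradient of an integer-valued function that equals $a$ at $0$ and $\xi$ off $Q_n$. With $f(j)=\pi_{Q_n}(\eta_0=j)/\pi_{Q_n}(\eta_0=0)$, the inequality becomes
\begin{equation}\label{eq:rs}
\pi_{Q_n}^\xi(\eta_0=a)^2f(j)^2\le\pi_{Q_n}^\xi(\eta_0=a+j)\,\pi_{Q_n}^\xi(\eta_0=a-j)\,.
\end{equation}
In particular, $\xi=0$ and $a=j$ give $f(2j)\ge f(j)^4$.

By Lemma~\ref{lem:mid}(a), the even function $f$ is log-concave, and so it is nonincreasing on $j\ge0$. Let $\ell$ be the largest integer with $f(\ell)\ge\frac12$. Then $f(j)\le2^{-j/(\ell+1)}$ for $j>\ell$, and $\sum_jf(j)\ge\ell+\frac12$. Hence $\E_{Q_n}\eta_0^2\le C(\ell+1)^2$, and Theorem~\ref{thm:lammers} gives $\ell\ge c\sqrt{\log L}$. For $j\ge\ell$, choosing $i$ with $2^i\ell\in[j,2j)$ yields
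\[
f(j)\ge f(2^i\ell)\ge2^{-4^i}\ge2^{-4j^2/\ell^2}\,.
\]
Thus $b=\lfloor\varepsilon\log L\rfloor$ satisfies $f(2b)\ge L^{-1/5}$ if $\varepsilon>0$ is a small enough constant.

Choose $N\ge cL$ disjoint boxes $Q_{n+1}(x_i)\subset\Lambda$, and condition on $\eta$ off $\bigcup_iQ_n(x_i)$. The heights $\eta_{x_i}$ become independent. Call $i$ \emph{good} if $|\eta_{x_i}|\le b$ has conditional probability at least $\frac12$. By~\eqref{eq:roughtail} and Markov's inequality, w.h.p.\ at least $N/2$ indices are good. For a good $i$, some value $a\in[-b,b]$ has conditional probability at least $1/(4b+2)$. By~\eqref{eq:rs} with $j=2b$, the conditional probability of $\eta_{x_i}\ge b$ is then at least $L^{-2/5}/(4b+2)^2\ge L^{-1/2}$. Therefore
\[
\pi_\Lambda(X_L<b)\le o(1)+(1-L^{-1/2})^{N/2}=o(1)\,,
\]
which completes the proof.\qed

\end{document}
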